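# Spherical harmonics whose entire nodal set is prescribed

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge3$. We prove that every nonempty, antipodally symmetric, closed hypersurface of $S^n$ is isotopic to the *entire* nodal set of a spherical harmonic, in every sufficiently large degree of the necessary parity. This determines all isotopy types of regular nodal sets on round spheres. We prove the same for joint nodal sets of $m\ge3$ spherical harmonics of equal degree.

## 1. Results

Let $\mathcal H_N$ be the space of real spherical harmonics of degree $N$ on $S^n$, that is, the Laplace eigenfunctions with eigenvalue $N(N+n-1)$. We write $V(f)$ for the zero set of a map $f$, and call $f$ *regular* if $0$ is a regular value. In our statements and proofs, isotopies are smooth ambient isotopies commuting with the antipodal map.

**Previous results.** Enciso, Peralta-Salas and Torres de Lizaur [EPT] considered a codimension $m$ submanifold of $S^n$ with trivial normal bundle, connected if $m=1$. They proved that, up to a diffeomorphism, it is a *union of components* of the joint nodal set of $m$ elements of $\mathcal H_N$, for all large odd $N$. They also treated the standard torus, and [EGP] treats other flat tori and unlinked collections of hypersurfaces. Canzani and Sarnak [CS], building on [SW], showed that every possible diffeomorphism type and nesting tree occurs with positive frequency among the nodal components of random monochromatic waves. These constructions take place in balls of radius $O(1/N)$ and do not control the rest of the nodal set.

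The entire nodal set is understood on $S^2$. Extending work of Lewy [L], Eremenko, Jakobson and Nadirashvili [EJN] realized every nonempty symmetric system of disjoint closed curves. In higher dimensions I know of results only for special families. For example, Jung and Zelditch [JZ] obtained connected nodal sets of large expected genus on $S^3$.

**New results.** For a closed hypersurface $\Sigma=-\Sigma$ of $S^n$, put $\sigma(\Sigma)=(-1)^k$, where $k$ is the number of times a generic path joining two antipodal points crosses $\Sigma$. If $\psi\in\mathcal H_N$ is regular and $N\geq1$, then $V(\psi)$ is nonempty and symmetric, and $\sigma(V(\psi))=(-1)^N$. In large degree there is no other restriction.

**Theorem 1.** *Let $n\ge3$ and let $\Sigma=-\Sigma$ be a nonempty closed smooth hypersurface of $S^n$, not necessarily connected. For every sufficiently large $N$ with $(-1)^N=\sigma(\Sigma)$, there is a regular $\psi\in\mathcal H_N$ whose entire nodal set is isotopic to $\Sigma$.*

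Thus every nonempty closed smooth hypersurface of $\mathbb{RP}^n$ is isotopic to the zero set of a homogeneous *harmonic* polynomial. For example, let $\Sigma_0$ be any closed hypersurface in an open hemisphere, with arbitrarily knotted, linked or nested components. Up to isotopy, $\Sigma_0\cup-\Sigma_0$ is an entire nodal set in every large even degree. Its union with the equator is one in every large odd degree.

**Theorem 2.** *Let $n\ge3$ and $\sigma=\pm1$. Let $f:S^n\to\mathbb R^m$ be smooth and regular, with $f(-p)=\sigma f(p)$ and $V(f)\ne\emptyset$. For every sufficiently large $N$ with $(-1)^N=\sigma$ there is $\psi\in(\mathcal H_N)^m$ such that:*

*(a) if $m\ge3$, then $\psi$ is regular and $V(\psi)$ is isotopic to $V(f)$;*

*(b) if $m=2$, then $V(f)$ is isotopic to a union of components of $V(\psi)$, along which $d\psi$ has rank two.*

The hypothesis in (a) is necessary, since $\psi$ is itself such a map $f$. By regularity, all these configurations are stable under $C^1$-small perturbations.

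The two theorems contain the spherical case of [EPT]. To see this, move the submanifold into a hemisphere and extend the projection of a trivial tubular neighbourhood to a generic odd map $f$. I do not remove the extra components when $m=2$, and I make no claim about tori.

**Method.** We first make a defining function of $\Sigma$ harmonic on a family of discs that fills the complement of a long thin tube (§3). Adding a high power of a holomorphic coordinate gives a family of complex polynomials. Its real part vanishes on $\Sigma$ and on some trivial spheres (§§4–5). We cancel these spheres by moving critical values (§6), then raise the degree and pass to spherical harmonics (§7).

The final rescaling generalizes the one in [L, EJN]. Families of complex polynomials were used to construct links in [BD]. Raising the degree is in the spirit of Viro's patchworking.

## 2. Preliminaries

Fix $\sigma=\pm1$. A function is *symmetric* if $f(-p)=\sigma f(p)$. The degrees $d,N$ always satisfy $(-1)^d=(-1)^N=\sigma$. All constructions are made symmetrically, either by averaging or by repeating a local modification at the antipode. A path of regular symmetric functions induces an isotopy of zero sets.

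For $\sigma=\sigma(\Sigma)$, the hypersurface $\Sigma$ has a regular symmetric defining function. Indeed $\Sigma=V(g)$ for some regular $g$, because $S^n$ is simply connected, and we can take $g(p)+\sigma g(-p)$.

**Coordinates.** Write points of $S^n$ as $(Z,X)\in\mathbb C\times\mathbb R^{n-1}$, and let $Y=S^{n-2}$. The circle $X=0$ is the *axis*. Its complement has coordinates
$$z=Z/|X|\in\mathbb C,\qquad y=X/|X|\in Y.$$
Where $Z\neq0$ we also use $\theta=\arg Z$, $x=X/|Z|\in\mathbb R^{n-1}$ and $r=|x|=1/|z|$.

**Tame functions.** Consider $U=\operatorname{Re}(cz^d)+e$ on $\mathbb C\times Y$, with $d\ge1$ and a constant $c\ne0$. It has no singular zero where $|e|+|e_\theta|/d<|cz^d|$. There we say that the first term *dominates*.

A symmetric $U$ is *tame* if $|e|+|e_\theta|=o(|z|^d)$ uniformly as $z\to\infty$. Cutting off $e$ at a large radius and multiplying by $(1+|z|^2)^{-d/2}$ then gives a smooth function on $S^n$. We use this function to define $V(U)$ and the nodal domains of $U$. Up to isotopy the cutoff does not matter. For large $L$, the part of $V(U)$ in $|z|\ge L$ consists of $2d$ discs, the *caps*. They cut the axis into $d$ positive and $d$ negative arcs.

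A *polynomial family* of degree $d$ is a function
$$P(z,y)=cz^d+\sum_{k<d}a_k(y)z^k,\qquad P(-z,-y)=\sigma P(z,y),$$
with smooth complex coefficients $a_k$ and a constant $c\neq0$. Its real part is tame.

**Bubbles.** A *bubble* of a regular function is the closure of a nodal domain, when this closure is diffeomorphic to a closed ball. We say that $f$ *realizes $\Sigma$ up to bubbles* if we have *marked* a symmetric collection of pairwise disjoint bubbles, and $V(f)$ minus their boundaries is isotopic to $\Sigma$.

We shall use the following observation twice.

**(R)** Suppose that in $r\le r_1$ the zero set is independent of $y$, and is given by disjoint arcs in the $(\theta,r)$-annulus. An arc with both ends on the axis that encloses no other arc bounds a bubble, namely a half-disc rotated about its diameter. If all other arcs cross the annulus, then after deleting these bubbles we can straighten the other arcs to radial segments by an isotopy.

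A *merging* in a path $f_t$ is a singular zero $q$ of some $f_{t_0}$ which is a nondegenerate critical point of index one, with $\partial_tf_t(q)<0$. Just before $t_0$, the set $\{f_t<0\}$ has two local components near $q$, the *lobes*. The merging is *good* if exactly one lobe lies in a marked bubble. That bubble is then unmarked. We use the same terms for $-f_t$.

**Lemma 3.** *Suppose that $f_0$ realizes $\Sigma$ up to bubbles and that $f_1$ is regular. Suppose that the only singular zeros in the symmetric path $f_t$ are finitely many good mergings, and that simultaneous ones involve distinct marked bubbles. Then $f_1$ realizes $\Sigma$ up to the remaining marked bubbles.*

*Proof.* By the Morse lemma, a good merging takes the connected sum of the boundary of a marked bubble $B$ with an unmarked component, along an arc whose interior misses the zero set. Shrinking the ball $B$ along the arc shows that, up to isotopy, this just deletes $\partial B$. The isotopy is supported near $B$ and the arc. These supports are disjoint for simultaneous mergings, so the isotopy can be made equivariant. ∎

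**Classical tools.** Besides standard differential topology and elliptic regularity, we use three facts.

**(AB)** Consider a smooth family of Beltrami coefficients of modulus less than one, supported in a fixed disc. The solutions of the Beltrami equation normalized by $W(z)=z+O(1/z)$ are unique, are diffeomorphisms of $\mathbb C$, and depend smoothly on the parameters [AB, ES].

**(LL)** Consider polynomials of degree $d$ with fixed top two coefficients and $d-1$ distinct critical values. The map sending such a polynomial to its set of critical values is a covering of the space of $(d-1)$-point subsets of $\mathbb C$ [LZ, §5.1].

**(Ru)** Let $\Omega_y$ be a smooth compact family of finite disjoint unions of closed smooth Jordan domains. A smooth function $F(w,y)$ that is holomorphic in $w$ near $\bigcup_y\Omega_y\times\{y\}$ is a $C^k$-limit on that set of polynomials in $w$ with coefficients smooth in $y$. Indeed, locally in $y$ one writes $F$ as a Cauchy integral over a fixed contour and applies Runge's theorem to the kernel. One then uses a partition of unity in $y$.

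## 3. A defining function that is harmonic on discs

Call a function on a closed Euclidean ball *simple* if it has no critical points and its restriction to each concentric sphere has exactly two critical points, both nondegenerate.

Simplicity is a $C^2$-open condition. Indeed, the functions $y\mapsto(g(ry)-g(0))/r$ form a compact family in $C^2(Y)$, with a nonzero linear function at $r=0$. For the same reason, a function is simple on all small balls about a noncritical point, uniformly in compact families.

Hence the following condition on a function $f$ on $S^n$ is $C^2$-open.

**(C)** For each $\theta$, the function $f(\theta,\cdot)$ on $|x|\le1$ is simple or has no zeros.

**Proposition 4.** *There is a regular symmetric $f$, with $V(f)$ isotopic to $\Sigma$, such that:*

1. *$f$ satisfies (C), and its restriction to the axis is regular;*
2. *each $f(\cdot,y)$ is harmonic on $|z|\le1$ for a positively oriented complex structure $J_y$ on this disc. The family $J_y$ is smooth, and $z\mapsto-z$ carries $J_y$ to $J_{-y}$.*

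*Proof.* **Step 1: interpolation in $\theta$.** Start with a regular symmetric defining function $f$. After a perturbation, $f|_{z=0}$ is regular and $d_xf\ne0$ at the zeros of $f$ on the axis. Replace $f(z,y)$ by $f(\chi(|z|)z,y)$, where $\chi$ vanishes near $0$ and equals $1$ outside a tiny interval. The $y$-derivatives keep the function regular during this change. So we may assume that $f=f_\infty(y)$ for $|x|\ge L$, where $L>1$.

By Sard's theorem there is an arbitrarily fine partition $\{\theta_k\}$ of the circle, invariant under adding $\pi$, such that each $f(\theta_k,\cdot)$ is regular. Let $f^\flat$ be the interpolant of $f$ that is piecewise affine in $\theta$. For a fine partition, its values and one-sided first derivatives are uniformly close to those of $f$.

The pair $(f^\flat,d_xf^\flat)$ does not vanish on the compact set
$$(S^1\times\{0\})\cup\bigcup_k\bigl(\{\theta_k\}\times\{|x|\le L\}\bigr).$$
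Fix $R\in(0,1)$ so small that, for each $(\theta,x_0)$ in this set, $f^\flat(\theta,\cdot)$ is simple or has no zeros on $|x-x_0|\le R$.

**Step 2: hiding the corners in a tube.** An *excursion* is a path $\lambda(\tau)e$ in $\mathbb R^{n-1}$, where $e$ is a unit vector and $\lambda$ is a bump function with range $[0,L]$. Choose an even smooth path $\gamma_0(\tau)$, supported in $(-1,1)$ and made of finitely many successive excursions, such that the open balls $B(\gamma_0(\tau),R)$ cover $\{|x|\le L\}$.

A partition of unity gives a smooth $w(\tau,x)\ge0$, even in $\tau$, with
$$\operatorname{supp}w\subset\{|\tau|<1,\ |x-\gamma_0(\tau)|<R\},\qquad \int w(\tau,x)\,d\tau=1\quad(|x|\le L).$$

Let $\kappa>0$ be small. For $\theta_k\in[0,\pi)$ and $|\theta-\theta_k|\le\kappa$, put $\gamma(\theta)=\gamma_0((\theta-\theta_k)/\kappa)$. Extend $\gamma$ by $\gamma(\theta+\pi)=-\gamma(\theta)$, and by zero elsewhere. Set
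$$T=\{|x-\gamma(\theta)|\le R\},\qquad K=S^n\setminus\operatorname{int}T.$$

Near $\theta_k$, the function $f^\flat$ is an affine function of $\theta$ plus $j_k(x)(\theta-\theta_k)_+$, where $j_k=0$ for $|x|\ge L$. For $\theta_k\in[0,\pi)$, replace $(\theta-\theta_k)_+$ by
$$\int(\theta-\theta_k-\kappa\tau)_+\,w(\tau,x)\,d\tau,$$
and do the same symmetrically at $\theta_k+\pi$. Since $w$ is even, nothing changes for $|\theta-\theta_k|\ge\kappa$.

The resulting function $u_0$ is smooth, and
$$\partial_\theta^2u_0=0\quad\text{on }K.$$
As $\kappa\to0$, $u_0$ tends to $f^\flat$ with all $x$-derivatives, while $\partial_\theta u_0$ stays between the adjacent slopes of $f^\flat$. Fix a small $\kappa$. Then $u_0$ is $C^1$-close to $f$, and it is simple or has no zeros on each slice $\theta=\text{const}$ of $T$.

**Step 3: a fibration of $K$.** We construct an odd submersion $p:K\to Y$ with $\partial_\theta p=0$ that maps each sphere $\partial T\cap\{\theta=\text{const}\}$ diffeomorphically onto $Y$.

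Fix $0<\epsilon<R/(4L)$. Choose a smooth function $\ell$ on $[0,L]$ with $0\le\ell(\lambda)\le\min(\lambda,R/2)$ and $\ell(\lambda)=\lambda$ for $\lambda\le\epsilon$. Choose a nondecreasing smooth $\chi$, equal to $0$ for $t\le-2\epsilon$ and to $1$ for $t\ge-\epsilon$. Put
$$\beta(\lambda,t)=\ell(\lambda)+\chi(t)(\lambda-\ell(\lambda)).$$
Then $\beta_t\ge0$ and $R+\beta t>0$ for $|t|\le1$.

For an excursion in direction $e$, define
$$\phi_\lambda(\omega)=\frac{\beta e+R\omega}{|\beta e+R\omega|},\qquad \omega\in Y,\quad t=\omega\cdot e.$$
This is a diffeomorphism of $Y$. It is rotationally symmetric about $e$ and a local diffeomorphism at $\pm e$. The cotangent of its polar angle is $(\beta+Rt)/(R\sqrt{1-t^2})$, whose $t$-derivative has the sign of $\beta_t(1-t^2)+R+\beta t>0$.

Suppose $\gamma(\theta)=\lambda e$ and $(\theta,x)\in K$. Write $x=x_1e+x'$ with $x'\perp e$. If
$$|x'|<R,\qquad x_1<\lambda,\qquad \nu:=x_1+\sqrt{R^2-|x'|^2}>0,$$
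then $x=\nu e+R\omega$ with $\nu\le\lambda$, $\omega\in Y$ and $\omega\cdot e<0$. On this region, the trail of the moving ball, put $p=\phi_\nu(\omega)$. Everywhere else put $p=y$.

The two formulas agree when $\nu\le\epsilon$ and when $|x'|$ is close to $R$. Also $x_1\neq\lambda$ on $K\cap\{|x'|<R\}$. So $p$ is smooth and locally independent of $\theta$. It is a submersion in $x$, because $(\nu,\omega)$ are coordinates on the trail. On the sphere $x=\lambda e+R\omega$ it equals $\phi_\lambda(\omega)$. Thus $p$ has the required properties.

Replacing $\gamma$ by $t\gamma$, $0\le t\le1$, gives a smooth family $(T_t,K_t,p_t)$ with $T_0=\{r\le R\}$ and $p_0=y$. Extend $p_t$ slightly into $T_t$. Near $\partial T_t$, the functions $\theta$, $|x-t\gamma(\theta)|^2$ and $p_t$ form coordinates. By a partition of unity, $\partial_t$ lifts to an equivariant vector field on $[0,1]\times S^n$ that annihilates the first two functions on $T_t$ and annihilates $p_t$ on $K_t$.

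The time-one map $\Phi$ of this field sends the discs $K_0\cap\{y=\text{const}\}$ to the fibres of $p$. On $T_0$ it preserves $\theta$ and the distance to the centre of each slice. In particular the fibres of $p$ are discs.

**Step 4: exact harmonicity.** Away from $z=0$, a fibre of $p$ is locally the product of a $\theta$-interval and a curve in $\mathbb R^{n-1}$. Let $s$ be arclength on that curve. For small $\eta>0$, give the fibres the metric $d\theta^2+\eta^{-2}ds^2$ on $|x|\le L+2$. Patch it by a fixed cutoff to a fixed smooth fibre metric on $|x|\ge L+3$. On the first region the fibre Laplacian is
$$\Delta_\eta=\partial_\theta^2+\eta^2\partial_s^2.$$

Let $O=\bigcup_\theta B(\gamma(\theta),R)$. Let $\mathcal E$ be the space of restrictions to $K$ of functions in $C_c^\infty(S^1\times O)$.

The map $\partial_\theta^2:\mathcal E\to\mathcal E$ is onto. Indeed, every circle $S^1\times\{x\}$ with $x\in O$ meets $\operatorname{int}T$. So an extension of the right-hand side can be changed inside $T$ to have zero mean on each such circle. We then integrate twice in $\theta$, taking primitives with zero mean.

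Moreover $\partial_s^2u_0\in\mathcal E$. Indeed, $u_0=f_\infty\circ p$ unless $x$ lies in $\{|x|\le L\}$ or in one of the sets $\{\nu e+R\omega:\epsilon\le\nu\le L,\ \omega\cdot e\le-\epsilon\}$. These are compact subsets of $O$.

Hence there are symmetric $u_j\in\mathcal E$, $j\ge1$, with $\partial_\theta^2u_{j}=-\partial_s^2u_{j-1}$. The sum $v=\sum_{j=0}^k\eta^{2j}u_j$ satisfies
$$\Delta_\eta v=\eta^{2k+2}\partial_s^2u_k.$$
On each fibre solve $\Delta_\eta v'=\Delta_\eta v$ with zero boundary values. Then $v'$ is smooth and symmetric, and
$$\|v'\|_{C^2(K)}\le C\eta^{-A}\|\Delta_\eta v\|_{C^A(K)},$$
with $A,C$ independent of $\eta$ and $k$.

To justify this bound, use $\Phi$ to work on a fixed disc. The inverse ellipticity constant and each derivative of the coefficients are bounded by powers of $1/\eta$. The constants in the energy estimate and in the Sobolev estimates up to the boundary depend polynomially on finitely many of these bounds. Derivatives in $y$ are estimated by differentiating the equation.

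Take $2k+2>A$. As $\eta\to0$, the fibrewise harmonic function $v-v'$ tends to $u_0$ in $C^2(K)$. Fix a small $\eta$ and extend $v-v'$ to a symmetric function on $S^n$ that is $C^2$-close to $u_0$. Pull back by $\Phi$ and by the dilation $x\mapsto Rx$. The fibre metrics define the structures $J_y$, and (C) holds by openness. A last perturbation near the axis makes the restriction to the axis regular. ∎

## 4. Adding a high power creates only bubbles

**Proposition 5.** *Let $0<r_0<1$. Let $f_t$, $0\le t\le1$, be a smooth path of regular symmetric functions on $S^n$ that agree near the axis and on $\{r=r_0\}$. Suppose that $f_0$ satisfies (C), and that its restrictions to the axis and to $\{r=r_0\}$ are regular.*

*Then the following holds for all large $N$. If $h$ is symmetric, $\|h\|_{C^4(S^n)}\le N^{-2}$, and*
$$U=f_1+h+N^{-1}\operatorname{Re}(r_0z)^N$$
*is regular, then $U$ realizes $V(f_0)$ up to bubbles.*

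*Proof.* Consider the functions
$$F+N^{-1}\operatorname{Re}(\rho z)^N=F+N^{-1}A\cos N\theta,\qquad A=(\rho/r)^N,$$
where $0<\rho\le r_0$ and $F=f_t+O(1/N)$ in $C^4$. Below, the constants $c,C>0$ do not depend on $N,t,\rho$.

There are no singular zeros in $r\ge(1+r_0)/2$, where the added term is exponentially small. Elsewhere a singular zero satisfies
$$d_yF=0,\qquad NF+rF_r=0,\qquad Ae^{iN\theta}=rF_r+iF_\theta.\tag{1}$$
So $F=O(1/N)$ at such a point. Regularity of $f_t$ and of its restriction to the axis now gives $|rF_r+iF_\theta|\ge c$. Therefore
$$c\le A\le C,\qquad r=\rho\,(1+O(1/N)).\tag{2}$$

**Step 1: reduction to $t=0$.** Here $\rho=r_0$. By (1) and (2), singular zeros can only occur near the points $q\in\{r=r_0\}$ where $f_0=0$ and $d_yf_0=0$. At such a point $f_0$ has a nondegenerate extremum in $y$ by (C), and $\partial_\theta f_0\ne0$ by hypothesis. So there are finitely many such points. Choose cutoffs $\chi_q$ with disjoint supports, equal to $1$ near $q$. We use functions
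$$F=f_t+th+N^{-1}\sum_q\alpha_q\chi_q,$$
with constants $\alpha_q$ bounded independently of $N$.

Near $q$, let $\mu_t(z)$ be the extremal value in $y$ of $f_t+th$. Put $r_0z=\exp(i\theta_N+\zeta/N)$, where $\theta_N\in(2\pi/N)\mathbb Z$ is nearest to $\theta(q)$. Singular zeros near $q$ correspond to critical points, with critical value $-\alpha_q$, of
$$N\mu_t+\operatorname{Re}e^\zeta=\kappa_N+\operatorname{Re}(b_t\zeta+e^\zeta)+O(1/N).\tag{3}$$
This expansion holds in $C^2$ on compact sets of $\zeta$. Because the $f_t$ agree on $\{r=r_0\}$, the constant $\kappa_N$ is bounded and independent of $t$, and $\operatorname{Im}b_t=-\partial_\theta f_0(q)\ne0$. Only bounded $\zeta$ matter, by (2) and because $\mu_t=O(1/N)$ at a singular zero while $\partial_\theta\mu_t\neq0$.

The critical points of the model in (3) are the points $\log(-b_t)+2\pi ik$, and they are nondegenerate. Its critical values form the progression
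$$\kappa_N+G(t)+\omega\mathbb Z,\qquad G(t)=\operatorname{Re}\bigl(b_t\log(-b_t)-b_t\bigr).$$
The spacing $\omega=2\pi|\partial_\theta f_0(q)|$ does not depend on $t$.

Since $U$ is regular, at $t=1$ the number $0$ lies strictly between two consecutive critical values of the left side of (3). Keeping $t=1$, move $-\alpha_q$ from $0$ to the midpoint $-\alpha_q^*$ of this gap. Then decrease $t$ to $0$, with $\alpha_q=\alpha_q^*+G(1)-G(t)$. The $\alpha_q$ remain bounded and no singular zero occurs.

We may therefore replace $f_1+h$ by a function $F=f_0+O(1/N)$. By (2), a further $O(1/N)$ change supported in $r\le r_0/2$ is harmless. We use it to put the zeros of $a(\theta):=F|_{\rm axis}$ in $(\pi/N)\mathbb Z$.

Now fix $N$ and $F$. We follow $U_\rho=F+N^{-1}\operatorname{Re}(\rho z)^N$ as $\rho$ increases to $r_0$.

**Step 2: small $\rho$.** For a tiny $\delta$, deform $F$ through the functions $F(\theta,(1-t\chi(r/\delta))x)$, where $\chi=1$ on $[0,1/2]$ and $\chi=0$ on $[1,\infty)$. These functions are regular because $a$ is.

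This deformation creates no singular zero of $U_\rho$ in $r\le\delta$. By (1), such a zero would have $\theta$ within $O(\delta)$ of a zero of $a$, and also $\cos N\theta=O(\delta)$. But $|\cos N\theta|=1$ at the zeros of $a$.

Take $\rho\ll\delta$. In $r\ge\delta/4$ the added term is negligible. In $r\le\delta/2$ the deformed zero set is
$$(r/\rho)^N=-\frac{\cos N\theta}{Na(\theta)}.$$
By (R), $U_\rho$ realizes $V(F)$ up to bubbles. There is one marked bubble $B_I$ for each component $I$ of $\{\cos N\theta\ne0\}$ such that $a$ has no zero on $\bar I$ and $a\cos N\theta<0$ on $I$. This bubble contains the arc $I$ of the axis.

**Step 3: every singular zero is a good merging.** Let $(\theta_*,r_*,y_*)$ be a singular zero of $U_\rho$. As $F=O(1/N)$ there, (C) and compactness show that $F(\theta,\cdot)$ is simple, uniformly for $\theta$ near $\theta_*$. So $y_*$ is the minimum or the maximum point of $F(\theta_*,r_*,\cdot)$. We treat the minimum. The other case follows by reversing all signs.

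Let $\mu(\theta,r)=\min_yF(\theta,ry)$ for $0\le r\le1$. By simplicity, $\mu$ is smooth with bounded $C^2$ norm, and $\mu_r\le-c$. Equations (1) become
$$g:=\mu+r\mu_r/N=0,\qquad Ae^{iN\theta}=r\mu_r+i\mu_\theta.\tag{4}$$
In particular $\mu(\theta_*,r_*)>0$ and $\cos N\theta_*<0$. Let $I$ be the component of $\{\cos N\theta<0\}$ containing $\theta_*$.

*The interval $I$ carries at most one singular zero during the whole path.* We have $g_r\le-c$ and $|g_\theta|\le C$. So two solutions of (4), possibly for different $\rho$, satisfy $|r-r'|\le C|\theta-\theta'|$. By (2) and (4),
$$\tfrac2\pi N|\theta-\theta'|\le|e^{iN\theta}-e^{iN\theta'}|\le C|\theta-\theta'|.$$
Thus $\theta=\theta'$, and then $r=r'$ and $\rho=\rho'$.

*The singular zero is a merging.* In the variables $(\log r,\theta)$, the Hessian of $N^{-1}A\cos N\theta$ has eigenvalues $\pm NA$, while that of $\mu$ is bounded. Together with the nondegenerate minimum in $y$, this gives a nondegenerate critical point of index one. Also $\partial_\rho U_\rho<0$.

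*The bubble $B_I$ exists.* We have $a(\theta_*)=\mu(\theta_*,0)>cr_*>0$. Suppose that $a$ vanishes at some $\theta_0\in\bar I$, necessarily the midpoint. Then $r_*=O(1/N)$, so $\mu_\theta(\theta_*,r_*)$ has the sign of $a'(\theta_0)$. By (4), so does $\sin N\theta_*=-\sin N(\theta_*-\theta_0)$. This forces $a(\theta_*)<0$, a contradiction.

*The merging is good.* Let $\Gamma(r)$ be the curve of minimum points at the angle $\theta_*$. Then
$$\frac{d}{dr}\bigl(r^NU_\rho(\Gamma(r))\bigr)=Nr^{N-1}g(\theta_*,r).$$
So $U_\rho\circ\Gamma$ is negative except for a nondegenerate maximum at $r_*$. Just before the merging, $\Gamma$ therefore joins one lobe to the arc $I$, and the other lobe to $\Gamma(1)$.

At $\Gamma(1)$ we have $F\le O(1/N)-c(1-r_*)<0$ and $\cos N\theta<0$. So the zero set never passes through this point as $\rho$ varies. It starts outside the marked bubbles and hence stays outside them. By induction on the mergings, each earlier one has unmarked only the bubble of its own interval. So $B_I$ is still marked, and it contains exactly one lobe.

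Lemma 3 completes the proof. ∎

## 5. A polynomial family

**Proposition 6.** *There is a polynomial family $P$ such that $\operatorname{Re}P$ is regular and realizes $\Sigma$ up to bubbles.*

*Proof.* Take $f$ and $J_y$ from Proposition 4.

**Step 1: welding.** Solve the $J_y$-Cauchy–Riemann equation formally along $|z|=1$, with initial value $z$. Borel's lemma gives a smooth odd function $\zeta(z,y)$, equal to $z$ on the circle, such that $\bar\partial_{J_y}\zeta$ vanishes there to infinite order. The maps $(1-t)z+t\zeta$ are diffeomorphisms near the circle.

So there is an isotopy $\Theta_t$, preserving $y$ and supported near the circle, that fixes the circle pointwise and has $\Theta_1=\zeta$ near it. Put $g_t=f\circ\Theta_t^{-1}$ for $0\le t\le1$.

The structure $(\Theta_1)_*J_y$ on the disc and the standard structure outside it form a smooth complex structure on $\mathbb C$. Let $w=W_y(z)=z+O(1/z)$ be its holomorphic coordinate, given by (AB). By uniqueness, $W_{-y}(-z)=-W_y(z)$.

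On $\Omega_y=W_y(\{|z|\le1\})$ we have $g_1\circ W_y^{-1}=\operatorname{Re}F$. Here $F$ is holomorphic in $w$ and jointly smooth up to the boundary, normalized by $\operatorname{Im}F(W_y(0),y)=0$.

**Step 2: approximation.** Extend $F$ smoothly. Then $\bar\partial F$ vanishes to infinite order on $\bigcup_y\Omega_y\times\{y\}$. Cut off $\bar\partial F$ to a shrinking neighbourhood of this set, and subtract its Cauchy transform in $w$ from $F$. This changes $F$ arbitrarily little in $C^2$ and makes it holomorphic near the set.

By (Ru), there is a symmetric polynomial $q(w,y)$ in $w$ such that $\tilde g=\operatorname{Re}q(W_y(z),y)$ is as $C^2$-close to $g_1$ on $|z|\le1$ as we wish. The same then holds on $|z|\le1+\delta$ for some small $\delta>0$.

Choose a symmetric $g_2$ that is $C^2$-close to $g_1$ on $S^n$, equals $\tilde g$ on $|z|\le1+\delta$, and equals $f$ near the axis. Join $g_1$ to $g_2$ linearly. By Sard's theorem, choose $r_0$ very close to $1$, with $1<1/r_0<1+\delta$, such that $g_2|_{r=r_0}$ is regular.

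The restrictions of all the $g_t$, $0\le t\le2$, to $\{r=r_0\}$ are $C^2$-close to each other. Take a fixed cutoff $\chi(r)$, supported in $(1/2,2)$ and equal to $1$ near $r=1$, and put
$$f_t=g_t+\chi(r)\,(g_2-g_t)|_{r=r_0}.$$
This path starts $C^2$-close to $f$ and ends at $g_2$. After reparametrization it satisfies the hypotheses of Proposition 5.

**Step 3: Faber polynomials.** Let $E_N(w,y)$ be the polynomial part at infinity of $(W_y^{-1}(w))^N$. It is monic of degree $N$ and symmetric. For $b>1$, the Cauchy integral of $(W_y^{-1})^N$ over $W_y(\{|z|=b\})$ equals $E_N$ inside the contour and $E_N-(W_y^{-1})^N$ outside it.

Using two such contours with $b<1/r_0$, we see that
$$r_0^N\bigl(E_N(W_y(z),y)-z^N\bigr)$$
is exponentially small in $N$, uniformly on $\mathbb C\times Y$. So are its $\theta$-derivative and its derivatives of any fixed order.

Set
$$P=q+N^{-1}r_0^NE_N+\ell(y),$$
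where $\ell$ is a real constant if $\sigma=1$ and a real linear function if $\sigma=-1$. By Sard's theorem we can take $\ell$ arbitrarily small with $\operatorname{Re}P$ regular. For large $N$, $P$ is a polynomial family.

On $|z|\le1+\delta$ we have
$$\operatorname{Re}P(W_y(z),y)=g_2+h+N^{-1}\operatorname{Re}(r_0z)^N,$$
where $h$ extends symmetrically to $S^n$ with $\|h\|_{C^4}\le N^{-2}$. On $|z|\ge1+\delta$, the term $N^{-1}\operatorname{Re}(r_0z)^N$ dominates in both sides of this formula, and hence along the linear path between them. By Proposition 5, the left side realizes $\Sigma$ up to bubbles.

Finally, scaling the Beltrami coefficient to zero deforms $W_y$ to the identity. This joins the left side to $\operatorname{Re}P$ through regular tame functions. ∎

## 6. Removing the bubbles

**Proposition 7.** *There is a polynomial family $P$ such that $\operatorname{Re}P$ is regular and $V(\operatorname{Re}P)$ is isotopic to $\Sigma$.*

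*Proof.* Start from Proposition 6, and let $d$ be the degree. It suffices to remove one antipodal pair of marked bubbles. Changing the sign of $P$ if necessary, assume that some marked bubble is negative.

By the minimum principle in $z$, each negative nodal domain contains a negative arc of the axis. Since $\Sigma\ne\emptyset$, some negative domain is unmarked. So some of the $d$ negative arcs lie in marked bubbles and some do not.

Let $y_0$ be a regular value of the projection $\{\operatorname{Re}P=0\}\to Y$. Then $P(\cdot,y_0)$ has no critical value on $i\mathbb R$, and neither do nearby polynomials. So we can deform $P$ near $\pm y_0$, keeping $\operatorname{Re}P$ regular, until it equals a fixed polynomial $P^0$ on a small ball $D\ni y_0$. We may take $P^0$ to have $d-1$ critical values, with distinct imaginary parts and nonzero real parts.

For each critical value $v$, the ray $v-[0,\infty)$ has two lifts starting at the corresponding critical point. They end on two negative arcs. The $d$ preimages of a point far to the left correspond to the $d$ negative arcs, and the monodromy around $v$ along this ray transposes the two arcs.

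These transpositions generate the monodromy group, which is transitive. So for some $v$, one of the two arcs lies in a marked bubble and the other does not. Necessarily $\operatorname{Re}v>0$, since otherwise the lifts would join the two arcs within one nodal domain.

By (LL), there is a smooth path $P^s$, $s\ge0$, in which this critical value is $v-s$ and the others stay fixed. The ray never meets another critical value, so its lifts always end on the same two arcs.

Choose $\beta\ge0$ with compact support in $D$, whose only critical point in $\{\beta>0\}$ is a nondegenerate maximum $\beta(y_0)=1$. For $0\le t\le\operatorname{Re}v+1$, replace $P$ over $D$ by $P^{t\beta(y)}$, and do the same symmetrically over $-D$.

A singular zero over $D$ requires $t\beta(y)=\operatorname{Re}v$ and $d\beta(y)=0$. So it occurs only for $y=y_0$ and $t=\operatorname{Re}v$. It is a saddle in $z$, and the real part of the critical value has a nondegenerate minimum in $y$ and decreases in $t$. So it is a merging. The two lifts join its lobes to the two arcs, so it is good. Lemma 3 removes one pair of bubbles. ∎

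## 7. Proof of Theorem 1

Call a polynomial family of degree $N$ *algebraic* if each coefficient $a_k$ is the restriction to $Y$ of a polynomial of degree at most $N-k$.

**Proposition 8.** *For all large $N$ with $(-1)^N=\sigma$, the family in Proposition 7 can be chosen algebraic of degree $N$.*

*Proof.* Take $P$ of degree $d$ from Proposition 7. Rotating and dilating $z$, make its leading coefficient $i/d$. Approximate its other coefficients $a_k$ in $C^1$ by polynomials, of degree at most $d_0$ say, with $d_0\geq1$.

Write $N=d+2M$, with $M\ge2$ and $N\ge d+1+d_0$. Put
$$B(z)=i\int_0^z\zeta^{d-1}\prod_{j=1}^M(1-\zeta^2/j^2)\,d\zeta.$$
For small $\delta>0$ and $0\le t\le M+1$, set
$$Q_t=B(z)+\delta\,(z^{d+2}+t\,y_1z^{d+1})+\sum_{k<d}\delta^{2(d-k)}a_k(y)z^k.$$
These are algebraic families of degree $N$. We show that $Q_{M+1}$ has the required zero set.

As $\delta\to0$, the function $\delta^{-2d}Q_t(\delta^2z,y)$ tends to $P$, locally with all derivatives. On $C\delta^2\le|z|\le c$ the term $\operatorname{Re}(iz^d/d)$ dominates, for $C$ large and $c$ small. So the zero set in $|z|\le c$ is regular, and is a copy of $V(\operatorname{Re}P)$ with its caps removed.

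The remaining critical points in $z$ are simple and lie near $\pm1,\dots,\pm M$. At the one near $j$, the critical value has real part
$$\delta j^{d+1}(j+ty_1)+O(\delta^2),\tag{5}$$
where the error is estimated in $C^2$ in $(t,y)$.

The planar set $\{\operatorname{Re}B=0\}$ contains the real line. It has $2d-2$ further branches at $0$, and two further branches at each $\pm j$. It has no other singular points and, by the maximum principle, no cycles. So these branches run disjointly to infinity. With the real line they account for all $2N$ ends, so there is nothing else.

Let $D_j$ be the negative region adjacent to the interval $(j,j+1)$ for $0\le j<M$, and let $D_M$ be the one adjacent to $(M,\infty)$. At the vertex $j$, the two negative quadrants belong to $D_{j-1}$ and $D_j$.

At $t=0$ the number (5) is positive, so these quadrants are separated. Outside $|z|\le c$ we can then cut off the terms containing the $a_k$ without creating singular zeros. Each of $D_1,\dots,D_M$ and their antipodes becomes a region bounded by one arc with both ends at infinity. The remaining $2d$ arcs join $|z|=c$ to infinity. By (R), $\operatorname{Re}Q_0$ realizes $\Sigma$ up to these $2M$ bubbles.

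By (5), as $t$ increases there is exactly one singular zero near $z=j$, at $t\approx j$ and $y\approx(-1,0,\dots,0)$. It is a merging of the domains containing $D_j$ and $D_{j-1}$. These mergings occur in the order $j=1,\dots,M$. So at the $j$-th one, $D_j$ is still marked and $D_{j-1}$ is not. All of them, and their antipodes, are therefore good. By Lemma 3, no marked bubble remains at $t=M+1$. ∎

**Passage to spherical harmonics.** Let $Q=\sum_{k\le N}a_k(y)z^k$ be algebraic. By symmetry, $a_k$ has the parity of $N-k$. Multiplying its monomials by powers of $|y|^2$, we may take it homogeneous of degree $N-k$.

The homogeneous polynomial $H_0=\operatorname{Re}\sum_k a_k(X)Z^k$ restricts on $S^n$ to $(1+|z|^2)^{-N/2}\operatorname{Re}Q$. For $Q$ as in Proposition 8, this restriction is regular. Its zero set is isotopic to $\Sigma$, since the leading term dominates near the axis.

Define the homogeneous polynomial of degree $N$
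$$H_\epsilon=\operatorname{Re}\sum_k\sum_{j\ge0}\frac{(-\epsilon^2)^j\,k!}{4^j\,j!\,(k+j)!}\,|Z|^{2j}Z^k\,\Delta_X^ja_k(X).\tag{6}$$
Since $\Delta_Z(|Z|^{2j}Z^k)=4j(j+k)|Z|^{2j-2}Z^k$, we have $(\Delta_Z+\epsilon^2\Delta_X)H_\epsilon=0$. Therefore
$$\psi(Z,X)=H_\epsilon(Z,\epsilon X)$$
is harmonic, and $\psi|_{S^n}\in\mathcal H_N$.

As $\epsilon\to0$, $H_\epsilon\to H_0$ in $C^1(S^n)$. So for small $\epsilon>0$, $H_\epsilon$ is regular on $S^n$ with zero set isotopic to $\Sigma$. The zero cones of $\psi$ and $H_\epsilon$ differ by a positive diagonal linear map, which induces an isotopy of $S^n$. This proves Theorem 1. ∎

## 8. Proof of Theorem 2

**Lemma 9.** *Let $P$ be a polynomial family whose coefficients are polynomials in $y$, with $\operatorname{Re}P$ regular. Put $S=\{\operatorname{Re}P=0\}\subset\mathbb C\times Y$ and $S_L=S\cap\{|z|\le L\}$, with $L$ large. Every smooth real function $g$ on $\mathbb C\times Y$ is a $C^1(S_L)$-limit of functions $\operatorname{Re}q$, where $q$ is a polynomial in $z$ with coefficients smooth in $y$.*

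*Proof.* **Step 1.** We first make $g$ harmonic in $z$ near $\Lambda=\{\partial_zP=0\}$, by a $C^1$-small change.

The set $\Lambda$ is compact and semialgebraic, and its projection to $Y$ has finite fibres. So it has a finite filtration by closed sets
$$\emptyset=\Lambda_{-1}\subset\Lambda_0\subset\dots\subset\Lambda$$
in which each $\Lambda_i\setminus\Lambda_{i-1}$ is a submanifold immersed in $Y$ by the projection. To obtain it, remove at each stage the top-dimensional smooth points where the projection is an immersion. What remains has smaller dimension.

Suppose $\Delta_zg=0$ near $\Lambda_{i-1}$. By a partition of unity, near $\Lambda_i$ we can write $\Delta_zg$ as a finite sum of functions $k$ of the following kind. Each is supported in a product $D\times O$ of a disc and a ball, such that $\Lambda_i\cap(2D\times O)$ lies in the graph of a smooth map $z_0:O\to D$.

Take the logarithmic potential of $k$ in $z$ and subtract its first-order Taylor polynomial in $z$ at $z_0(y)$. Multiply by a cutoff supported in $2D$ and equal to $1$ near $\bar D$. The sum $e$ of the resulting functions satisfies $\Delta_ze=\Delta_zg$ near $\Lambda_i$, and $e=de=0$ on $\Lambda_i$.

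Let $\chi_\delta$ equal $1$ near $\Lambda_i$, be supported within distance $\delta$ of it, and satisfy $|d\chi_\delta|\le C/\delta$. Then $\|\chi_\delta e\|_{C^1}=O(\delta)$, and $g-\chi_\delta e$ is harmonic in $z$ near $\Lambda_i$. Induction on $i$ completes this step.

**Step 2.** Let $\mathcal A$ be the closure of the functions $\operatorname{Re}q$ in $C^1(S_L)$. Consider
$$\pi=(\operatorname{Im}P,y):S\to\mathbb R\times Y.$$
On $S$ we have $\operatorname{Im}P\cdot\operatorname{Re}q=\operatorname{Re}(-iPq)$. By Weierstrass approximation, $\mathcal A$ is therefore closed under multiplication by smooth functions of $\pi$.

The map $\pi$ is proper, has finite fibres, and is a local diffeomorphism off $\Lambda$. Surround the points of one fibre by small disjoint closed discs $D_a\subset\mathbb C$. Near each of these points, $g|_S=(\beta_a\circ\pi)\operatorname{Re}G_a$, with $\beta_a$ smooth and $G_a$ holomorphic in $z$. Indeed, take $G_a=1$ at a point off $\Lambda$, and $\beta_a=1$ at a point of $\Lambda$.

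By (Ru), locally in $y$, polynomials approximate the function equal to $G_a$ on $D_a$ and to $0$ on the other discs. Hence $(\chi\circ\pi)g\in\mathcal A$ whenever $\chi$ is supported close enough to the image of this fibre. A partition of unity on $\mathbb R\times Y$ gives $g\in\mathcal A$. ∎

*Proof of Theorem 2.* After a generic linear change of the target, $f_1$ and $(f_1,f_2)$ are regular. By Proposition 8 and an isotopy, we may assume that $V(f_1)=V(\operatorname{Re}P_1)$ for an algebraic family $P_1$. Use the notation of Lemma 9 for $P_1$. Choose $L$ so that $V(f_1)$ is the union of $S_L$ and the caps.

The caps are disjoint discs, permuted freely by the antipodal map. An isotopy of $V(f_1)$ shrinks them into small discs that miss $V(f_1,f_2)$. Extend this isotopy to $S^n$ and pull $f$ back by it. We may thus assume that $V(f_1,f_2)$ lies in the interior of $S_L$.

By Lemma 9 and symmetrization, choose $P_2$ with $\operatorname{Re}P_2$ close to $f_2$ in $C^1(S_L)$. Adding a tiny higher power of $z$ makes $P_2$ a polynomial family. Choose the phase of this term so that the real parts of the leading terms of $P_1$ and $P_2$ have no common zero on $|z|=1$. Then
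$$E=\{\operatorname{Re}P_1=\operatorname{Re}P_2=0,\ |z|\ge L\}$$
is compact and disjoint from $S_L$.

(a) Choose a smooth symmetric map $g:\mathbb C\times Y\to\mathbb R^{m-2}$ that equals $(f_3,\dots,f_m)$ on $S_L$ and has no zero on $E$. This is possible for both parities. The ends of $S$ are permuted freely, so we can take $g$ to be a nonzero constant on the part of $E$ in each end.

Apply Lemma 9 on some $S_{L'}\supset S_L\cup E$ to approximate $g$ by $(\operatorname{Re}P_3,\dots,\operatorname{Re}P_m)$. Again add tiny leading terms with generic phases. The map $(\operatorname{Re}P_1,\dots,\operatorname{Re}P_m)$ has no zeros outside $S_L$. On $S_L$, its last $m-1$ components are $C^1$-close to those of $f$. So it is regular, and its zero set is isotopic to $V(f)$.

By the choice of phases, the real parts of any two leading terms have no common zero on $|z|=1$. So any two components have no common zero for large $|z|$. We may therefore approximate all lower coefficients by polynomials in $y$ without changing the isotopy type.

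Now let $N$ be large. For $j=1,\dots,m$ in turn, add to $P_j$ a term $c_jz^N$ with generic phase. Since $m\ge3$, at each stage two *other* components confine the joint zero set to a compact set that does not depend on $c_j$. So a sufficiently small $c_j\ne0$ preserves regularity and the isotopy type. The generic phase preserves the condition on leading terms.

All the $P_j$ are now algebraic of degree $N$. The real parts of their homogenizations have no common zero on the axis. Applying (6) to every component, with the same small $\epsilon$, proves (a).

(b) Approximate the coefficients of $P_2$ by polynomials, add tiny multiples of $z^N$ to $P_1$ and $P_2$, and apply (6). Before the final linear change of variables, all these modifications are $C^1$-small on $|z|\le L$. In that region the joint zero set is regular, avoids $|z|=L$, and is isotopic to $V(f)$. It therefore persists as a union of components. ∎
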